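# Isomorphisms of Chevalley groups over arbitrary commutative rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all abstract isomorphisms between adjoint Chevalley groups of rank at least two over commutative rings, and between their subgroups containing the elementary subgroups. No hypothesis is imposed on the rings. Besides standard isomorphisms and special isogenies over perfect direct factors, there is exactly one further family. It changes the addition of the ring to $a+b+tab$, and it exists precisely in types $A_2,A_3,B_2,B_3,D_4,G_2$. In types $A_3$, $D_4$ and $G_2$ it gives counterexamples to standardness theorems in the literature.

## 1. Introduction

Rings are commutative with 1. Let $\Phi$ be a reduced irreducible root system of rank at least 2, taken up to isomorphism, so that $B_2=C_2$ and $A_3=D_3$. Let $G$ be the adjoint Chevalley–Demazure scheme of type $\Phi$, and let $E(R)\le G(R)$ be the elementary subgroup. Primes denote the same objects for a second root system $\Phi'$.

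### Previous results

Over fields, isomorphisms were classified by Steinberg, Humphreys and Borel–Tits [St, Hu, BT]. Petechuk treated linear groups of degree at least 4 and symplectic groups of degree at least 6 over commutative rings [P1, P3]. He also found nonstandard automorphisms of $SL_3$ and $GL_3$ [P2]; see also Li and Li [LL].

For general $\Phi$, after work of Abe [Ab] and Klyachko [Kl], the strongest statement is Bunina's [B2, B3]. It asserts that all automorphisms are standard, provided $1/2\in R$ in types $A_2,B_n,C_n,F_4$ and $1/6\in R$ in type $G_2$. Some rings with $1/3$ but without $1/2$ are treated for $G_2$ in [BV]. The recent extensions to isotropic groups [Gv] and twisted groups [BM] assume $1/2\in R$.

We remove all these restrictions for Chevalley groups.

### Four kinds of isomorphisms

1. A ring homomorphism $f$ induces a group homomorphism $f_*$, which is bijective if $f$ is.

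2. Let $Y=\operatorname{Aut}(G)=G\rtimes\operatorname{Aut}(\mathrm{Dyn}\,\Phi)$. The elements of $Y(R)$ are the products of inner automorphisms of $G(R)$ and graph automorphisms. The latter may vary over idempotent components of $R$.

3. Suppose $\Phi$ has two root lengths, with squared ratio $p\in\{2,3\}$, and $\Phi'$ is its dual. Write $\alpha\mapsto\alpha'$ for the natural bijection, which exchanges long and short roots. The *special isogeny* $s:G_{\mathbb F_p}\to G'_{\mathbb F_p}$ sends $x_\alpha(a)$ to $x_{\alpha'}(\pm a)$ for long $\alpha$, and to $x_{\alpha'}(\pm a^p)$ for short $\alpha$. The signs are $+$ for simple roots and their negatives. The composite $s's$ is Frobenius. Hence $s$ is bijective on points in a *perfect* $\mathbb F_p$-algebra, that is, one with bijective Frobenius.

4. Call $t\in R$ *admissible* if $t^2=0$ and $t(a^2-a)=0$ for all $a\in R$. Let $R_t$ be the set $R$ with its own multiplication and the new addition
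$$a\oplus b=a+b+tab.$$
This is a ring. For $\Phi$ in
$$\mathcal E=\{A_2,\ A_3,\ B_2,\ B_3,\ D_4,\ G_2\}$$
we construct in §4 an isomorphism $\tau_t:G(R)\to G(R_t)$. For every $\Phi$ put $\tau_0=\mathrm{id}$.

If $R$ is reduced, or has no residue field $\mathbb F_2$, then only $t=0$ is admissible.

### Results

**Theorem A.** *Let $R,R'$ be nonzero rings, let $E(R)\le H\le G(R)$ and $E'(R')\le H'\le G'(R')$, and let $\theta:H\to H'$ be an isomorphism. There are decompositions $R=R_1\times R_2$ and $R'=R_1'\times R_2'$, with zero factors allowed, such that $\theta$ is the restriction of $\theta_1\times\theta_2$ for isomorphisms $\theta_i:G(R_i)\to G'(R_i')$ of the following forms.*

1. *If $R_1\ne0$, then $\Phi=\Phi'$ and*
$$\theta_1=y_1\circ\tau_t^{-1}\circ f_{1*}.$$
*Here $y_1\in Y(R_1')$, the element $t\in R_1'$ is admissible, and $f_1:R_1\to(R_1')_t$ is a ring isomorphism. Moreover $t=0$ unless $\Phi\in\mathcal E$.*

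2. *If $R_2\neq0$, then $\Phi$ has two root lengths, $\Phi'$ is its dual, $R_2$ is a perfect $\mathbb F_p$-algebra, and*
$$\theta_2=y_2\circ s\circ f_{2*}.$$
*Here $y_2\in Y'(R_2')$ and $f_2:R_2\to R_2'$ is a ring isomorphism.*

*All these data are determined by $\theta$.*

**Corollary B.** *For every $\Phi\in\mathcal E$, the group $G(\mathbb Z/8)$ has a nonstandard automorphism, and*
$$G(\mathbb Z/4)\cong G(\mathbb F_2[\varepsilon]/(\varepsilon^2)).$$

Thus [B1, Theorem 1], [B2, Theorem 1] and [B3, Theorem 2 and Corollary 1] fail as stated for the adjoint groups of types $A_3$ and $D_4$. Likewise [BV, Theorem 1] fails for $G_2(\mathbb Z/8)$. Theorem A gives the correction.

**Corollary C.** *For nonzero rings, $G(R)\cong G'(R')$ if and only if one of the following holds.*

- *$\Phi=\Phi'$ and $R\cong R'_t$ for an admissible $t$, where $t=0$ unless $\Phi\in\mathcal E$.*
- *$\{\Phi,\Phi'\}=\{B_n,C_n\}$ and $R\cong R'$ is a perfect $\mathbb F_2$-algebra.*

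**Corollary D.** *Let $\theta:H\to H'$ be an isomorphism between subgroups of Chevalley groups of arbitrary isogeny types, containing the elementary subgroups. Theorem A applies to the induced isomorphism $H/Z(H)\to H'/Z(H')$, which determines $\theta$ up to a central automorphism. If the target is simply connected and $\Phi\ne A_2,G_2$, then $t=0$.*

### Method

Following Petechuk and Bunina, we pass to residue fields, normalize the elements $x_\alpha(1)$, and then recover the ring. Schemes of normalizations appear in [Gv, BM], and the recognition of root subgroups as centralizers in [ST, BMP]. Deformation theory is applied to groups over complete local rings in [AB].

The main new steps are these:

- a single finitely generated ideal $J$ that measures the failure of normalization (§2);
- a computation of $H^1(E(\mathbb Z),\operatorname{Lie}G)$ in every characteristic (§3);
- a second-order argument showing that $J$ is locally killed by the maximal ideal (§6);
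- a proof that special isogenies occur only over perfect direct factors (§7).

## 2. Preliminaries

Fix a closed embedding $G\subset GL_N$. For an ideal $\mathfrak a$, let $G(\mathfrak a)$ be the kernel of reduction modulo $\mathfrak a$. Let $E(R,\mathfrak a)$ be the normal closure in $E(R)$ of the root elements with parameters in $\mathfrak a$. The *level* of $g$ is the finitely generated ideal spanned by the entries of $g-1$.

We have $[G(\mathfrak a),G(\mathfrak b)]\subset G(\mathfrak{ab})$. If $\mathfrak a^2=0$, then $G(\mathfrak a)=\mathfrak g\otimes\mathfrak a$, where $\mathfrak g=\operatorname{Lie}G$, and we write its elements as $1+v$. The map $Y(S)\to Y(S/\mathfrak a)$ is onto if $S$ is local or $\mathfrak a$ is nilpotent.

Besides basic structure theory [St, SGA3], we use four published results.

**(T1)** $E(R)$ is normal in $G(R)$ [Ta]. Applied to the ring $R\times_{R/\mathfrak a}R$, this gives $[E(R),G(\mathfrak a)]\subset E(R,\mathfrak a)$.

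**(T2)** $G(R)/E(R)$ is solvable if $R$ is finitely generated [HV]. Hence it is locally solvable for every $R$.

**(T3)** For a field $k$, the group $\Sigma(k)=[E(k),E(k)]$ is nonabelian simple and has trivial centralizer in $G(k)$, and $G(k)/\Sigma(k)$ is abelian. Every isomorphism $\Sigma(k)\to\Sigma'(k')$ has the form $y\varphi_*$ with $\Phi=\Phi'$, or the form $ys\varphi_*$. Here $\varphi$ is a field isomorphism and $y\in Y'(k')$ [St, Hu, BT]. This includes the derived groups of $B_2(2)$ and $G_2(2)$, which are the alternating group of degree 6 and $PSU_3(3)$.

**(T4)** Let $G_{sc}$ be the simply connected cover of $G$. A homomorphism from $G_{sc}(\mathbb Z)$ to the points of a linear algebraic group over a field of characteristic zero agrees with an algebraic homomorphism on a subgroup of finite index [Ma, Chapter VIII].

### The Lie algebra

Put $x_\alpha=x_\alpha(1)$ and $\Gamma=E(\mathbb Z)$. Let $\iota:\Gamma\to G(S)$ be the natural map, which we often omit from the notation. Let $X_\alpha$ be the root subgroup scheme.

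We have $\mathfrak g=\mathfrak t\oplus\bigoplus\mathbb Ze_\alpha$, where $\mathfrak t=\operatorname{Hom}(\mathbb Z\Phi,\mathbb Z)$. Write $v[0]$ for the toral component of $v$, and $v[\beta]$ for the coefficient of $e_\beta$. With $h_\alpha=\alpha^\vee$ and $h\in\mathfrak t$,
$$x_\alpha(a)h=h-a\alpha(h)e_\alpha,\qquad x_\alpha(a)e_{-\alpha}=e_{-\alpha}+ah_\alpha-a^2e_\alpha .$$
For $\beta\ne\pm\alpha$ we have $x_\alpha(a)e_\beta=e_\beta+\sum_{i\geq1}n_ia^ie_{\beta+i\alpha}$. Here $n_1=\pm(q+1)$ if the $\alpha$-string through $\beta$ starts at $\beta-q\alpha$.

In simply laced systems all roots count as long. Given a long root $\alpha$, call $\langle\beta,\alpha^\vee\rangle$ the *degree* of $\beta$. Only $\pm\alpha$ have degree $\pm2$. Let $\alpha^\perp$ be the set of roots of degree 0.

The roots of degree 1 span the ambient space, because their span contains $\alpha$ and is Weyl invariant. So each $\gamma\in\alpha^\perp$ is a difference of two such roots, and $\alpha$ is a sum of two. In particular they generate $\mathbb Z\Phi$, and $h_\alpha\neq0$ over every field.

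For $\beta$ of degree $-1$ we have, omitting factors that are not roots,
$$[x_\alpha(a),x_\beta(b)]=x_{\alpha+\beta}(\pm ab)\,x_{\alpha+2\beta}(\pm ab^2)\,x_{\alpha+3\beta}(\pm ab^3)\,x_{2\alpha+3\beta}(na^2b^3)\tag{1}$$
for some integer $n$.

For any root $\alpha$ put $Z_\alpha=\{\beta\in\Phi:\alpha+\beta\notin\Phi\cup\{0\}\}$. For long $\alpha$, this is the set of roots of nonnegative degree.

**Lemma 1.** *Let $k$ be a field and $V=\mathfrak g_k$.*

*(a) Let $\alpha$ be long, and grade $V=\bigoplus V_i$ by degree. Then $(x_\alpha-1)V=N_\alpha:=kh_\alpha\oplus V_1\oplus V_2$. The map $x_\alpha-1$ sends $V_{\ge0}$ onto $V_2$ and induces an isomorphism $V_{<0}\to N_\alpha/V_2$. A vector $v$ is fixed by $x_\alpha$ exactly when $v\in V_{\geq0}$ and $\alpha(v[0])=0$.*

*(b) If $\alpha$ is long, or if $\Phi=G_2$, the common fixed space of the $x_\beta$ with $\beta\in Z_\alpha$ is $ke_\alpha$. In particular $V^\Gamma=0$.*

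*Proof.* Part (a) follows from the formulas above.

For (b), first let $\alpha$ be long and let $v$ be fixed. Then $v=v_0+v_1+v_2$, and $[e_\beta,v_0]=0$ for all $\beta$ of degree 1. Since these roots generate $\mathbb Z\Phi$, we get $v[0]=0$. Taking $\beta$ at the start of a $\gamma$-string gives $v[\gamma]=0$ for $\gamma\in\alpha^\perp$.

Now let $\beta$ have degree 1. If $\beta$ is long, invariance under $x_{\alpha-\beta}$ gives $v[\beta]=0$. If $\beta$ is short and $\Phi\ne G_2$, apply (a) to the long root $\alpha-2\beta\in\alpha^\perp$. If $\beta$ is short in $G_2$, invariance under $x_{\alpha-\beta}$ and $x_{\alpha-2\beta}$ gives $3v[\beta]=2v[\beta]=0$.

Finally let $\alpha$ be short in $G_2$. Applying (a) to the long roots of $Z_\alpha$ gives $v\in h+ke_\alpha$, with $h$ killed by all long roots. Invariance under $x_\alpha$ gives $\alpha(h)=0$, so $h=0$. ∎

**Lemma 2.** *Let $(A,\mathfrak m,k)$ be a local ring.*

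*(a) If $g\in G(\mathfrak m)$ centralizes a subgroup of $G(A)$ that has no nonzero fixed vector in $\mathfrak g_k$, then $g=1$.*

*(b) Let $\alpha$ be as in Lemma 1(b). If $g\in G(\mathfrak m)X_\alpha(A)$ commutes with $x_\beta$ for all $\beta\in Z_\alpha$, then $g\in X_\alpha(A)$.*

*Proof.* (a) Let $\mathfrak b$ be the level of $g$. The image of $g$ in $\mathfrak g\otimes\mathfrak b/\mathfrak{bm}$ is fixed, hence zero. So $\mathfrak b=\mathfrak{bm}$, and $\mathfrak b=0$ by Nakayama's lemma.

(b) Multiply $g$ by an element of $X_\alpha(A)$ so that $g\in G(\mathfrak m)$ and its $\alpha$-coordinate in the big cell vanishes. Its image in $\mathfrak g\otimes\mathfrak b/\mathfrak{bm}$ then has no $e_\alpha$-component, and is zero by Lemma 1(b). Conclude as in (a). ∎

### The ideal $J$

Since $\Gamma$ is finitely generated, $\operatorname{Hom}(\Gamma,G)$ is an affine scheme of finite type over $\mathbb Z$.

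**Lemma 3.** *The morphism $Y\to\operatorname{Hom}(\Gamma,G)$, $y\mapsto y\iota$, is a closed immersion. If $\Phi$ is self-dual with two root lengths, $s\iota$ is not in its image.*

*Proof.* Suppose that, over a field, $y$ sends $x_{\pm\alpha}$ to $x_{\pm\pi(\alpha)}$ for a permutation $\pi$ of the simple roots. The products $\prod x_\alpha$ and $\prod x_{-\alpha}$ over the simple roots are regular unipotent, so each lies in a unique Borel subgroup. Hence $y$ preserves both standard Borel subgroups and the torus, and is the graph automorphism given by $\pi$. This proves the last assertion. It also shows that $y\iota=\iota$ implies $y=1$ over fields. Lemma 2(a) extends this implication to local rings, and hence to all rings. So the morphism is a monomorphism.

A proper monomorphism is a closed immersion, so it remains to check the valuative criterion. Let $O$ be a discrete valuation ring with fraction field $K$ and uniformizer $\varpi$. Graph automorphisms preserve $\Gamma$, so it suffices to consider $g\in G(K)$ with $g\Gamma g^{-1}\subset G(O)$. Write $g=g_1\chi(\varpi)g_2$ with $g_i\in G(O)$ and $\chi$ a cocharacter. The reduction of $g_2\Gamma g_2^{-1}$ lies in the parabolic subgroup defined by $\chi$.

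But $\iota(\Gamma)$ lies in no proper parabolic subgroup over any field. In characteristic zero it is Zariski dense. In characteristic $\ell>0$, the Steinberg module is absolutely irreducible for $G_{sc}(\mathbb F_\ell)$, whereas a proper parabolic subgroup stabilizes the fixed space of its unipotent radical. Thus $\chi=0$ and $g\in G(O)$. ∎

For $\rho:\Gamma\to G(S)$, let $J(\rho)\subset S$ be the pullback of the ideal of this closed subscheme. It is finitely generated, commutes with base change, and is unchanged when $\rho$ is composed with an element of $Y(S)$. By construction,
$$J(\rho)\subset\mathfrak a\iff\rho\equiv y\iota\pmod{\mathfrak a}\text{ for some }y\in Y(S/\mathfrak a).\tag{2}$$

**Lemma 4.** *(a) Let $(A,\mathfrak m)$ be local and $\mathfrak a$ an ideal of $R$. Let $\rho:E(R,\mathfrak a)\to G(A)$ be a homomorphism that commutes with conjugation by $\Gamma$ and maps each $X_\alpha(\mathfrak a)$ into $G(\mathfrak m)X_\alpha(A)$. Then $\rho(x_\alpha(r))=x_\alpha(\nu(r))$ for an additive map $\nu$ independent of $\alpha$.*

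*(b) Let $E(R)\le H\le G(R)$, and let $\rho:H\to G(S)$ be a homomorphism with $\rho\iota=\iota$. Suppose that modulo each maximal ideal of $S$ it has the form $y\varphi_*$, with $\varphi$ a ring homomorphism. Then $\rho=f_*$ for a ring homomorphism $f:R\to S$.*

*Proof.* (a) By Lemma 2(b) and Weyl conjugation, the assertion holds for long roots. It also holds for the short roots of $G_2$, possibly with a different $\nu$. Formula (1) with $b=1$ now gives the assertion, with the same $\nu$, for all short roots.

(b) By Lemma 3, each $y$ equals 1. Applying (a) in all localizations of $S$ gives $\rho(x_\alpha(r))=x_\alpha(f(r))$, and (1) shows that $f$ is multiplicative. For $g\in H$, the element $f_*(g)^{-1}\rho(g)$ centralizes $f_*E(R)$ by (T1). It is therefore trivial by Lemma 3. ∎

## 3. The first cohomology of $\Gamma$

For a cocycle $c$ write $c_\alpha=c(x_\alpha)$. Note that $\Phi\in\mathcal E$ exactly when, for long $\alpha$, the system $\alpha^\perp$ has no component of rank at least 2.

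**Proposition 5.** *Let $k$ be a prime field and $V=\mathfrak g_k$. Then $H^1(\Gamma,V)=0$ unless $k=\mathbb F_2$ and $\Phi\in\mathcal E$.*

*In that case, each cocycle $c$ has an invariant $\lambda\in\mathbb F_2$ such that, for every long root $\alpha$,*
$$c(x_\alpha^2)=\lambda e_\alpha,\qquad c_\alpha\in V_{\geq0},\qquad \alpha(c_\alpha[0])=\lambda,\qquad c_\alpha[\gamma]=\lambda\quad(\gamma\in\alpha^\perp).$$
*The cocycle is a coboundary if and only if $\lambda=0$.*

*Proof.* Whenever $x_\mu$ and $x_\nu$ commute,
$$(x_\mu-1)c_\nu=(x_\nu-1)c_\mu.\tag{3}$$
We also use the homomorphism $\rho(g)=(1+\varepsilon c(g))g$ into $G(k[\varepsilon])$, where $\varepsilon^2=0$.

**Step 1: one long root.** Fix a long root $\alpha$, and put $v=c_\alpha$ and $h=v[0]$. By (3), $(x_\beta-1)v\in N_\alpha$ for $\beta\in Z_\alpha$. Reading off components gives four facts.

- (i) $v[-\alpha]=0$. Use any $\beta$ of degree 1.
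- (ii) If $\beta$ has degree $0$ or $-1$, then $v[\beta]=0$ unless $h_\beta\in kh_\alpha$. Use the toral component of $(x_{-\beta}-1)v$.
- (iii) $\gamma(h)=-v[-\gamma]$ for $\gamma\in\alpha^\perp$. Use the $e_\gamma$-component of $(x_\gamma-1)v$.
- (iv) If $\beta$ has degree $0$ or $-1$, and $\langle\beta,\delta^\vee\rangle=\pm1$ for a long $\delta\in\alpha^\perp$, then $v[\beta]=0$. Use $x_{\mp\delta}$.

Outside type $A$, all simple roots but one are orthogonal to the highest root. So outside type $A$ the common kernel of $\alpha^\perp$ in $\mathfrak t_k$ is $kh_\alpha$.

*Suppose $\operatorname{char}k\ne2$.* The element $\alpha^\vee(-1)\in\Gamma$ commutes with $x_\alpha$, so it fixes $v$ modulo $N_\alpha$. It acts as $-1$ on $V_{-1}$, so $v_{-1}=0$. For $\gamma\in\alpha^\perp$ we have $\gamma(h_\gamma)\neq0=\gamma(h_\alpha)$. Hence (ii) and (iii) give $v[\gamma]=\gamma(h)=0$. Outside type $A$, this proves $v\in N_\alpha$.

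In type $A$, some $n=\beta^\vee(-1)$ inverts $x_\alpha$. The cocycle identity gives $nv\equiv-v$ modulo $N_\alpha$. Since $v\equiv h$ and $nh=h$, again $v\in N_\alpha$.

*Suppose $k=\mathbb F_2$.* Let $\beta$ have degree $-1$. Evaluating $\beta$ shows $h_\beta\neq h_\alpha$. If $h_\beta=0$, then $\langle\alpha,\beta^\vee\rangle=-2$, and (iv) applies with $\delta=\alpha+2\beta$. Hence $v\in V_{\geq0}$, and
$$c(x_\alpha^2)=(x_\alpha-1)v=\lambda e_\alpha,\qquad\text{where }\lambda=\alpha(h).$$
Since $x_\alpha^2$ acts trivially on $V$, the number $\lambda$ vanishes on coboundaries. It is independent of $\alpha$ by Weyl conjugation.

Let $\gamma$ lie in a component of $\alpha^\perp$ of rank at least 2. Choose $\mu\ne\pm\gamma$ in that component, not orthogonal to $\gamma$. If $|\mu|\le|\gamma|$, then $\mu(h_\gamma)\neq0=\mu(h_\alpha)$, and (ii) applies. Otherwise (iv) applies. Thus
$$v[\gamma]=\gamma(h)=0\quad\text{on components of rank at least 2.}\tag{4}$$

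Next let $\delta\in\alpha^\perp$ be long, and suppose that $\alpha,\delta$ lie in a subsystem $A_3$ of long roots. This is always so in $A_n$, $D_n$ and $B_n$ with $n\geq3$. Write $\alpha+\delta=\beta_1+\beta_2$ with $\beta_i$ of degree 1 in that subsystem. All four root elements commute. The $e_{\beta_i}$-component of (3) for $(\alpha,\beta_i)$ gives
$$\beta_i(h)=c_{\beta_i}[\beta_i-\alpha].$$
The $e_\delta$-component of (3) for $(\beta_1,\beta_2)$ says that these two right-hand sides are equal. Hence
$$\delta(h)=\alpha(h)=\lambda.\tag{5}$$

In types $A_n,B_n$ with $n\geq4$, and $D_n$ with $n\geq5$, equations (4) and (5) give $\lambda=0$ and $\gamma(h)=0$ for all $\gamma\in\alpha^\perp$. In types $C_n$ with $n\geq3$, $E_n$ and $F_4$, equation (4) gives $h\in kh_\alpha$, with the same conclusion.

For $\Phi\in\mathcal E$ we claim that $\gamma(h)=\lambda$ for all $\gamma\in\alpha^\perp$. In $B_2$ and $G_2$ this holds because $\alpha-\gamma\in2\mathbb Z\Phi$. By (5), only the short root in $B_3$ remains. There we may take $\alpha=\epsilon_1+\epsilon_2$ and $\gamma=\epsilon_3$. The functional $w\mapsto(\alpha+\gamma)(w[0])$ kills all coroots modulo 2, so it is $\Gamma$-invariant. Its composite with $c$ is a homomorphism, which vanishes on the commutator $x_\alpha$. This proves the claim, and (iii) gives $v[\gamma]=\lambda$.

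If $\lambda=0$, then $h$ is killed by $\alpha$ and $\alpha^\perp$. In every type this forces $h\in kh_\alpha$, so $v\in N_\alpha$.

It remains to prove, in any characteristic, that *if $c_\alpha\in N_\alpha$ for all long $\alpha$, then $c$ is a coboundary.*

**Step 2: all long roots.** By Lemma 1(a), the condition $c_\alpha-(x_\alpha-1)u\in ke_\alpha$ prescribes exactly the coordinates $u[\beta]$ with $(\alpha,\beta)<0$. Call the prescribed values $u^\alpha[\beta]$. Explicitly, $c_\alpha[0]=u^\alpha[-\alpha]h_\alpha$, and $u^\alpha[\beta]=\pm c_\alpha[\alpha+\beta]$ for $\beta\neq-\alpha$.

We show that the prescriptions for distinct long roots $\alpha,\delta$ agree wherever both are defined. For $\delta=-\alpha$ there is no overlap.

Suppose $(\alpha,\delta)\geq0$. After subtracting a coboundary we may assume $c_\alpha\in ke_\alpha$, that is, $u^\alpha=0$. By (3), $x_\alpha$ then fixes $c_\delta$. If $\alpha\perp\delta$, Lemma 1(a) gives $u^\delta[\beta]=0$ on the overlap. If the angle is $60^\circ$, it gives $u^\delta[-\delta]=0$, so the prescriptions agree at $-\delta$.

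If the angle is $120^\circ$, the overlap is the single root $-(\alpha+\delta)$. There both prescriptions agree with $u^{\alpha+\delta}$, by the preceding paragraph.

Return to the angle $60^\circ$. By the $120^\circ$ case we may arrange that $\rho(x_\alpha)\in X_\alpha$ and $\rho(x_{\delta-\alpha})\in X_{\delta-\alpha}$ simultaneously. Their commutator gives $\rho(x_\delta)\in X_\delta$. So $u^\alpha$ and $u^\delta$ agree on the whole overlap.

Subtracting one coboundary, we may therefore assume $c_\alpha\in ke_\alpha$ for all long $\alpha$.

**Step 3: short roots.** Let $\gamma$ be short. By (3), $c_\gamma$ is fixed by $x_\beta$ for every long $\beta$ with $(\beta,\gamma)\geq0$. By Lemma 1(a), $h=c_\gamma[0]$ is killed by all long roots. Also $c_\gamma[\mu]=0$ if $(\mu,\beta)<0$ for some such $\beta$.

In $G_2$ this gives $c_\gamma\in h+ke_\gamma$ and $3h=0$. Write $\gamma=\beta_1+\beta_2$ with $\beta_i$ short. Then $[x_{\beta_1},x_{\beta_2}]$ is $x_\gamma^{\pm2}$ times long root elements. The images under $\rho$ of all these elements lie in one Borel subgroup. Projecting to its torus gives $2h=0$. So $h=0$.

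In types $B,C,F$, write $\gamma=(\alpha_1+\alpha_2)/2$ with $\alpha_1,\alpha_2$ orthogonal long roots. The conditions above give
$$c_\gamma=h+a_1e_{\alpha_1}+ae_\gamma+a_2e_{\alpha_2}.$$
The same description applies to $\gamma-\alpha_2=(\alpha_1-\alpha_2)/2$. Apply $\rho$ to
$$[x_{\alpha_2}^{\,j},x_{\gamma-\alpha_2}]=x_\gamma^{\pm j}x_{\alpha_1}^{\pm j}.\tag{6}$$
Take $j=1$ and factor out the unipotent group with roots $\gamma-\alpha_2,\gamma,\alpha_1$. We obtain $b(h_{\alpha_2}-e_{\alpha_2})=\pm(h+a_2e_{\alpha_2})$ for some $b\in k$. So $h=-a_2h_{\alpha_2}$, and symmetrically $h=-a_1h_{\alpha_1}$.

If $\operatorname{char}k\ne2$, then $\alpha_2(h)=0$ gives $a_2=0$. If $\operatorname{char}k=2$, then (6) with $j=2$ gives $0=c(x_\gamma^2)=\gamma(h)e_\gamma=a_2e_\gamma$. In both cases $h=0$ and $a_1=a_2=0$.

**Step 4: the torus.** Now $\rho(x_\alpha)=x_\alpha(z_\alpha)$ with $z_\alpha\in1+\varepsilon k$ for every root. As $G$ is adjoint, a toral coboundary makes $z_\alpha=1$ for simple $\alpha$.

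Choose an $\alpha$-string $\beta,\dots,\beta+q\alpha$ with $q\geq1$ and $\beta\neq\pm\alpha$. The commutator formula gives $z_{\beta+i\alpha}=z_\beta z_\alpha^i$. Read from the other end, it gives $z_{\beta+(q-1)\alpha}=z_{\beta+q\alpha}z_{-\alpha}$. Hence $z_{-\alpha}=z_\alpha^{-1}$. The elements $x_{\pm\alpha}$ with $\alpha$ simple generate $\Gamma$, so $c=0$. ∎

## 4. The exceptional isomorphisms

**Lemma 6.** *For $\Phi\in\mathcal E$, the reduction $G(\mathbb Z/4)\to G(\mathbb F_2)$ has a homomorphic section.*

Such sections are studied in [Va], and the integral forms used below appear in [Gr].

*Proof.* Let $L$ be the root lattice $E_8$ or $E_7$, with quadratic form $(x,x)/2$. Over $\mathbb Z/4$, the group $SO(L)$ is split of type $D_4$ or $B_3$ respectively. The rotation subgroup $W^+$ of the Weyl group maps onto $SO(L)(\mathbb F_2)$. The kernel is $\{\pm1\}$ for $E_8$ and is trivial for $E_7$ [Bo, Ch. VI, §4, Exercises 1 and 3].

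The map $SO(L)(\mathbb F_2)\to G(\mathbb F_2)$ is bijective, and $-1$ dies in the adjoint group. So the image of $W^+$ in $G(\mathbb Z/4)$ maps isomorphically onto $G(\mathbb F_2)$.

A section exists exactly when some cocycle $G(\mathbb Z/4)\to\mathfrak g_{\mathbb F_2}$ is the identity on the congruence kernel. By restriction and projection, this property passes to any smooth subgroup $F$ whose Lie algebra is an $F$-equivariant direct summand of $\mathfrak g_{\mathbb F_2}$. This applies to $G_2\subset D_4$, by averaging over triality. It also applies to Levi subgroups, by the root decomposition.

The centre of a Levi subgroup $F$ is a split torus, so $F(\mathbb F_2)=F_{ad}(\mathbb F_2)$, and the property passes to $F_{ad}$. This gives $A_2$ and $A_3$ from $D_4$, and $B_2$ from $B_3$. ∎

Fix a section $\sigma$ once and for all. For $g\in\Gamma$ write $\sigma(\bar g)=(1+2c^0(g))g$ in $G(\mathbb Z/4)$. Then $c^0$ is a cocycle with $c^0(x_\alpha^2)=e_\alpha$, so it has $\lambda=1$. Since $\Gamma$ is finitely generated, Proposition 5 gives, for every $\mathbb F_2$-vector space $M$,
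$$M\xrightarrow{\ \sim\ }H^1(\Gamma,\mathfrak g\otimes M),\qquad t\mapsto[tc^0].\tag{7}$$

Let $t\in R$ be admissible, and let $I$ be the ideal generated by all $a^2-a$. Then $2,t\in I$ and $tI=0$. The operation $\oplus$ is associative because $t^2=0$. It has inverses because $1+ta$ is a unit. It is distributive because $tc^2=tc$. So $R_t$ is a ring, and $R_t/tR=R/tR$.

The ring $B=R/I$ is Boolean, so it consists of the locally constant functions $\operatorname{Spec}B\to\mathbb F_2$. Let $\widetilde B$ be the ring of locally constant functions $\operatorname{Spec}B\to\mathbb Z/4$. Let $[b]\in\widetilde B$ be the $\{0,1\}$-valued lift of $b\in B$. Since $[b][b']=[bb']$ and $[b]+[b']=[b+b']+2[bb']$, the map
$$\kappa:R\times_B\widetilde B\to R_t,\qquad(a,[\bar a]+2[b])\mapsto a+tb,$$
is a ring homomorphism. Applying $\sigma$ pointwise gives a section $G(B)\to G(\widetilde B)$. Define
$$\tau_t(g)=\kappa_*\big(g,\sigma(\bar g)\big).$$

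This is a homomorphism $G(R)\to G(R_t)$. It induces the identity on the common quotient $G(R/tR)$, and it leaves the matrices in $G(I)\supset G(tR)$ unchanged. It is therefore an isomorphism. For $g\in\Gamma$, the definition gives $\tau_t(g)=(1+tc^0(g))g$. Since $2t=0$, we also have
$$\tau_t^{-1}(g)=(1+tc^0(g))g\qquad(g\in\Gamma).\tag{8}$$

Moreover,
$$J(\tau_t^{-1}\iota)=tR.\tag{9}$$
Indeed, call this ideal $J$. Clearly $J\subset tR$. Modulo $J$ we have $\tau_t^{-1}\iota=y\iota$, and $y\equiv1\pmod t$ by Lemma 3. So $tc^0$ is a coboundary in $\mathfrak g\otimes(tR/J)$, and (7) gives $t\in J$.

*Proof of Corollary B.* In $(\mathbb Z/4)_2$ we have $1\oplus1=0$, so this ring is $\mathbb F_2[\varepsilon]/(\varepsilon^2)$.

In $(\mathbb Z/8)_4$ we have $1\oplus1=6$ and $6\oplus6=4$. So there is a ring isomorphism $f:\mathbb Z/8\to(\mathbb Z/8)_4$. By (9), the automorphism $\tau_4^{-1}f_*$ has $J=(4)\neq0$. Every standard automorphism has $J=0$, even if conjugation over an overring is allowed, as in [B3]. Central automorphisms play no role, because the centre is trivial. ∎

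Concretely, this automorphism is the identity modulo 4 and sends $x_\alpha(2)$ to $x_\alpha(6)$.

We can now describe all local deformations of $\iota$ to first order.

**Lemma 7.** *Let $(A,\mathfrak m,k)$ be local, and let $\rho:\Gamma\to G(A)$ satisfy $0\ne J(\rho)\subset\mathfrak m$. Then $\operatorname{char}k=2$, $\Phi\in\mathcal E$, and $J(\rho)=tA$ for some $t$. After composing with an element of $Y(A)$,*
$$\rho(g)\equiv(1+tc^0(g))g,\qquad\rho(x_\alpha^2)\equiv x_\alpha(2+t)\pmod{t\mathfrak m}.$$

*Proof.* Put $J=J(\rho)$ and arrange $\rho\equiv\iota\pmod J$. Modulo $J\mathfrak m$, the map $\rho$ defines a cocycle in $\mathfrak g\otimes J/J\mathfrak m$. If it were a coboundary, (2) would give $J=J\mathfrak m$, so $J=0$. Hence Proposition 5 gives $\operatorname{char}k=2$ and $\Phi\in\mathcal E$. By (7), a conjugation makes the cocycle equal to $tc^0$ with $t\in J$. Then $J\subset tA+J\mathfrak m$ by (2), so $J=tA$. ∎

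## 5. Residue fields

The usual normal structure theorems have exceptions in small characteristic. We prove what we need directly, by the classical method of using an element of the big cell.

**Lemma 8.** *If $R$ is an infinite domain, every nontrivial normal subgroup $N$ of $E(R)$ contains $E(R,\mathfrak a)$ for some ideal $\mathfrak a\ne0$.*

*Proof.* Let $K$ be the fraction field. "For small $a$" will mean "for all $a$ in some nonzero ideal". Call a root $\beta$ *good* if $x_\beta(a)\in N$ for small $a$. We start with an observation.

$(*)$ *Suppose the commutator (1) lies in $N$ for small $a,b$. Then all roots on its right-hand side are good. If $\alpha,\beta$ generate $G_2$, we assume here that the long roots are already good.*

This is clear for $A_2$. Otherwise choose $d\in R$ with $d^2\ne d$. Comparing the parameters $(a,bd)$ and $(ad,b)$ gives $x_{\alpha+2\beta}(ab^2(d^2-d))\in N$ for small $a,b$. So $\alpha+2\beta$ is good, and then so is $\alpha+\beta$.

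The group $E(R)$ is Zariski dense in the simple group $G_K$, so $N$ is dense too. Choose $g=uw_0b_0\in N$ in the open Bruhat cell. Here $w_0$ represents the longest Weyl element, $b_0$ lies in the Borel subgroup, and $u$ lies in its unipotent radical $U$.

Put $x'_\beta(a)=ux_\beta(a)u^{-1}$. Clearing denominators shows that, for small $a$, this element lies in $U(R)$ if $\beta>0$ and in $gU(R)g^{-1}$ if $\beta<0$. In both cases it lies in $E(R)$. Observation $(*)$ holds equally for the elements $x'_\beta$.

Let $\alpha$ be the highest root, so that $x'_\alpha(a)=x_\alpha(a)$. Choose $\beta$ of degree $-1$, long if possible. Modulo $N$, the element $x_\alpha(a)$ equals $gx_\alpha(a)g^{-1}\in uX_{-\alpha}(K)u^{-1}$, which commutes with $x'_\beta(b)$. Thus $[x'_\alpha(a),x'_\beta(b)]\in N$ for small $a,b$.

By $(*)$, the long root $\mu\in\{\alpha+\beta,\alpha+2\beta\}$ is good for the elements $x'$. Applying $(*)$ to $(\mu,-\beta)$ shows that $\alpha$ is good. We can now return to the original root elements. Weyl conjugation shows that all long roots are good, and $(*)$ with Weyl conjugation gives the short roots. ∎

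From now on, $\theta:H\to H'$ is as in Theorem A.

**Proposition 9.** *There is a bijection $\mathfrak p\leftrightarrow\mathfrak p'$ between the maximal ideals of $R$ and $R'$ such that $\theta(H\cap G(\mathfrak p))=H'\cap G'(\mathfrak p')$. The induced isomorphism over the residue fields has the form $y\varphi_*$ or $ys\varphi_*$.*

*Proof.* Fix $\mathfrak p'$, put $k'=R'/\mathfrak p'$, and let $\pi:H\to G'(k')$ be the reduction of $\theta$. By (T2), the normal subgroup $Q=\pi(E(R))$ of $\pi(H)$ is nontrivial. By (T3), $Q$ and all its nontrivial normal subgroups contain $\Sigma'(k')$.

Let $\mathfrak p$ be the largest ideal with $\pi(E(R,\mathfrak p))=1$. By (T1), $\pi(H\cap G(\mathfrak p))$ centralizes $Q$, so it is trivial. If $\mathfrak{ab}\subset\mathfrak p$, the images of $E(R,\mathfrak a)$ and $E(R,\mathfrak b)$ therefore commute, so one of them is trivial. Thus $\mathfrak p$ is prime.

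Replace $R$ by $R/\mathfrak p$ and $H$ by its image. Then $\pi$ is injective on $E(R)$. This follows from Lemma 8 if $R$ is infinite, and from (T3) if $R$ is a finite field. For any ideal $\mathfrak a\neq0$, the group $E(R/\mathfrak a)$ is now a quotient of the abelian group $Q/\Sigma'(k')$. So $\mathfrak a=R$, and $R$ is a field.

The kernel of $\pi$ centralizes $E(R)$, so it is trivial. By (T3), $\pi$ has the stated form on $\Sigma(R)$. It has the same form on $H$, since the centralizer of $\Sigma'(k')$ is trivial. The same argument for $\theta^{-1}$ gives the bijection. ∎

Call $\mathfrak p$ and $\mathfrak p'$ *ordinary* in the first case and *special* in the second. When $\Phi=\Phi'$, put $J=J(\theta\iota)\subset R'$. By Lemma 3, $\mathfrak p'$ is ordinary exactly when $J\subset\mathfrak p'$.

## 6. Ordinary maximal ideals

**Proposition 10.** *Let $\mathfrak p'$ be ordinary, and let $(A,\mathfrak m,k)$ be the localization of $R'$ at $\mathfrak p'$. If $JA\ne0$, then $\Phi\in\mathcal E$, $k=\mathbb F_2$ and $J\mathfrak m=0$.*

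*Proof.* Let $\rho:H\to G(A)$ be induced by $\theta$ and normalized as in Lemma 7. Thus $\Phi\in\mathcal E$, $\operatorname{char}k=2$ and $JA=tA\neq0$. Write $c=c^0$. By Lemma 4(b), $\rho\equiv f_*\pmod t$ for a ring homomorphism $f:R\to A/tA$, which maps $R$ onto $k$.

**The residue field.** We work modulo $t\mathfrak m$. Let $\alpha$ be long, let $r\in R$, and let $a\in A$ lift $f(r)$, with residue $\bar a$. Write
$$\rho(x_\alpha(r))=(1+td)x_\alpha(a),\qquad d\in\mathfrak g_k.$$
Commutation with $\rho(x_\beta)$ gives
$$(x_\beta-1)d=(x_\alpha(\bar a)-1)c_\beta\qquad(\beta\in Z_\alpha).\tag{10}$$

Suppose $\Phi\ne A_2$. Choose $\gamma\in\alpha^\perp$, long unless $\Phi=G_2$. Then $h_\gamma\neq0$. Since $c_\alpha[-\gamma]=1$, the toral component of (3) gives $h_\gamma=c_\gamma[-\alpha]h_\alpha$. Hence $c_\gamma[-\alpha]=1$. The $e_\alpha$-component of (10) for $\beta=\gamma$ is now
$$0=\bar a^2+\alpha(c_\gamma[0])\,\bar a.$$
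Every element of $k$ satisfies this quadratic equation, so $k=\mathbb F_2$.

Suppose $\Phi=A_2$. Then $c_\beta[-\alpha]=0$ for $\beta\in Z_\alpha$. So the right-hand side of (10) equals $\bar a(x_\alpha-1)c_\beta=\bar a(x_\beta-1)c_\alpha$. By Lemma 1(b), $d\in\bar ac_\alpha+ke_\alpha$. Squaring gives
$$\rho(x_\alpha(2r))=x_\alpha(2a+t\bar a^2).$$
On the other hand, write $\alpha=\beta+\delta$ and apply $\rho$ to $[x_\beta^2,x_\delta(r)]=x_\alpha(\pm2r)$. Since $G(tA)$ commutes with $G(\mathfrak m)$ modulo $t\mathfrak m$, we get
$$\rho(x_\alpha(2r))=x_\alpha((2+t)a).$$
Hence $\bar a^2=\bar a$, and again $k=\mathbb F_2$.

**Generators of $\mathfrak m$.** Modulo $t\mathfrak m$, the restriction of $\rho$ to $E(R,\mathfrak p)$ is $\Gamma$-equivariant, again because $G(tA)$ commutes with $G(\mathfrak m)$. By Lemma 4(a), there are elements $\nu(r)\in\mathfrak m$ with
$$\rho(x_\beta(r))\equiv x_\beta(\nu(r))\pmod{t\mathfrak m}\qquad(r\in\mathfrak p,\ \beta\in\Phi).$$
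Let $\mathfrak a$ be the ideal they generate. Modulo $\mathfrak a+t\mathfrak m$, the map $\rho$ kills $E(R,\mathfrak p)$. By (T1) and Lemma 2(a), it also kills $H\cap G(\mathfrak p)$. But $\theta(H\cap G(\mathfrak p))$ contains $X_\beta(\mathfrak p')$. Hence $\mathfrak a+t\mathfrak m=\mathfrak m$. Since $t\in\mathfrak m$, this gives $t\in\mathfrak a$, and so $\mathfrak a=\mathfrak m$.

**The second-order relation.** Let $\mathfrak b$ be an ideal that is generated by finitely many elements $\nu(r)$ and contains $2$ and $t$. Let $a=\nu(r)$ be one of these generators. Take $\alpha$ long and $\beta$ of degree $-1$, long unless $\Phi=B_2$. The element $[x_\alpha,x_\beta(r)]$ commutes with $x_\alpha$, so
$$[x_\alpha^2,x_\beta(r)]=[x_\alpha,x_\beta(r)]^2.\tag{11}$$

The images under $\rho$ of $x_\alpha^2$, $x_\beta(r)$ and $[x_\alpha,x_\beta(r)]$ lie in $G(\mathfrak b)$. Modulo $t\mathfrak m$ they equal $x_\alpha(2+t)$, $x_\beta(a)$ and $[x_\alpha,x_\beta(a)]$.

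For matrices in $G(\mathfrak b)$, commutators and squares modulo $t\mathfrak{mb}$ depend only on the matrices modulo $t\mathfrak m$. For squares this uses $2\in\mathfrak b$. So (11) gives
$$[x_\alpha(2+t),x_\beta(a)]\equiv[x_\alpha,x_\beta(a)]^2=[x_\alpha(2),x_\beta(a)]\pmod{t\mathfrak{mb}}.$$
Comparing $(\alpha+\beta)$-coordinates, we find $ta\in t\mathfrak{mb}$. Thus $t\mathfrak b=\mathfrak m\cdot t\mathfrak b$, and Nakayama's lemma gives $t\mathfrak b=0$. Every element of $\mathfrak m$ lies in such an ideal $\mathfrak b$. Therefore $t\mathfrak m=0$. ∎

**Proposition 11.** *If all maximal ideals are ordinary, then $\theta$ has the form in Theorem A(1), with unique data.*

*Proof.* By Proposition 10, checked at each localization, $J^2=0$ and $J(a^2-a)=0$ for all $a\in R'$. In particular $2J=0$. Also $J=0$ unless $\Phi\in\mathcal E$.

By (2) and (7), after composing with an element of $Y(R')$ we have $\theta(g)=(1+tc^0(g))g$ on $\Gamma$, with $t\in J$. This $t$ is admissible. By (8), $\tau_t\theta\iota=\iota$. Lemma 4(b) gives $\tau_t\theta=f_*$ for a ring homomorphism $f:R\to R'_t$.

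The map $f$ is injective because $\theta$ is. The group $G(f(R))$ contains $\tau_t(x_\alpha(a))$ for all $a\in R'$. Reducing modulo $t$ shows that $f(R)$ maps onto $R'/tR'$. Taking $a\in tR'$ shows $tR'\subset f(R)$. So $f$ is bijective.

For uniqueness, take two expressions for $\theta$. By (9), both parameters $t$ generate $J$. By Lemma 3, the two elements $y$ agree modulo $J$. So the two cocycles $tc^0$ are cohomologous in $\mathfrak g\otimes J$, and (7) shows that the parameters are equal. Lemma 3 now determines $y$, and hence $f$. ∎

## 7. Special maximal ideals

**Proposition 12.** *If all maximal ideals are special, then $\theta$ has the form in Theorem A(2), with unique data.*

*Proof.* Here $\Phi'$ is dual to $\Phi$, and all residue fields at maximal ideals have characteristic $p$. So every integer prime to $p$ is invertible in both rings. The hypothesis also holds for $\theta^{-1}$.

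**Step 1: $p$ is nilpotent in $R$.** It suffices to show that $u=\theta(x_\alpha)$ has finite order. Put $q=p+1$. The element $\theta(\alpha^\vee(q))$ conjugates $u$ to $u^{q^2}$.

Choose a finitely generated subring $S\subset R'$ over which this element and $\theta\iota$ are defined. If $\Phi=\Phi'$, then $J=R'$, and we enlarge $S$ so that $J(\theta\iota)$ is already the unit ideal over $S$. By primary decomposition, $S$ embeds in a finite product of Artinian local rings. Let $C$ be one of them, with residue field $K$. We show that $u$ has finite order in $G'(C)$.

Suppose $\operatorname{char}K>0$. Since $u$ is conjugate to $u^{q^2}$, its eigenvalues over $K$ are roots of unity. So $u$ has finite order in $G'(K)$. The kernel of $G'(C)\to G'(K)$ is torsion, which settles this case.

Suppose $\operatorname{char}K=0$. Then $C$ is a finite-dimensional algebra over a coefficient field $K$. So $G'(C)$ is the group of $K$-points of an extension of $G'_K$ by a unipotent group. By (T4), the map $G_{sc}(\mathbb Z)\to\Gamma\to G'(C)$ agrees with an algebraic homomorphism $\psi$ on a normal subgroup $\Delta$ of finite index. If $\psi$ is trivial, we are done.

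Otherwise $\psi$ projects nontrivially to $G'_K$. As $\dim G=\dim G'$, this projection is a central isogeny. So $\Phi=\Phi'$, and the projection comes from some $y\in Y(K)$. For $g\in\Gamma$, the element $y(g)^{-1}\theta(g)\in G(K)$ centralizes the dense image of $\Delta$, so it is trivial. Thus $J(\theta\iota)$ vanishes in $K$. This contradicts the choice of $S$.

**Step 2: $R$ is reduced of characteristic $p$.** By Step 1, it suffices to exclude a nonzero $a\in R$ with $a^2=pa=0$.

Suppose such an $a$ exists. For short $\gamma$, the elements $x_\gamma(a)=1+ae_\gamma$ are conjugate under $\Gamma$ up to inversion. They lie in $G(\mathfrak p)$ for every maximal ideal $\mathfrak p$. Choose a localization $(A,\mathfrak m)$ of $R'$ at a maximal ideal in which their images are nontrivial. These images have a common level $\mathfrak b\subset\mathfrak m$, and they define nonzero vectors
$$v_\gamma\in\mathfrak g'\otimes\mathfrak b/\mathfrak{bm}.$$
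After composing with an element of $Y'(A)$, each $\theta(x_\beta)$ acts on this space as $x_{\beta'}^{\pm1}$.

If $(\beta,\gamma)\geq0$, then $x_\beta$ fixes $e_\gamma$ modulo $p$, so it commutes with $x_\gamma(a)$. Lemma 1(b), applied to the long root $\gamma'$, gives $v_\gamma=e_{\gamma'}\otimes b_\gamma$ with $b_\gamma\neq0$.

Now take a long $\beta$ with $\langle\gamma,\beta^\vee\rangle=-1$. Since $a^2=0$, we have $[x_\beta,x_\gamma(a)]=x_{\beta+\gamma}(\pm a)$. Hence
$$(x_{\beta'}^{\pm1}-1)v_\gamma=\pm v_{\beta+\gamma}.$$
The left-hand side has a nonzero component at the short root $\beta'+\gamma'$. The right-hand side is supported at a long root. This is a contradiction.

By symmetry, $R'$ is also reduced of characteristic $p$.

**Step 3: normalization.** The isogeny $s$ identifies $E(\mathbb F_p)$ with $E'(\mathbb F_p)$. Consider $\rho=\theta s^{-1}\iota:\Gamma'\to G'(R')$. The ideal $J(\rho)$ lies in every maximal ideal.

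If $J(\rho)$ were nonzero in some localization, Lemma 7 would give $p=2$ and
$$1=\rho(x_\alpha^2)\equiv x_\alpha(t)\pmod{t\mathfrak m}$$
with $t\ne0$. This is impossible, since $t\notin t\mathfrak m$. So $J(\rho)=0$. After composing with a unique element of $Y'(R')$, we may assume $\theta=s$ on $E(\mathbb F_p)$.

**Step 4: the ring isomorphism.** Lemma 4(b) now applies to $s'\theta$ and gives $s'\theta=\varphi_*$ for a ring homomorphism $\varphi:R\to R'$.

As $R'$ is reduced, $s'$ is injective on $G'(R')$, and the preimage of $X_\alpha(R')$ is $X_{\alpha'}(R')$. Both facts can be checked over algebraically closed fields. Taking $\alpha$ long shows that $\varphi(r)=f(r)^p$ for a unique $f(r)\in R'$. By reducedness, $f$ is a ring homomorphism. Then $s'\theta=s'sf_*$, so $\theta=sf_*$.

Symmetrically, $\theta^{-1}=s'f'_*$. Composing gives $f'f(r)^p=r$ for $r\in R$, and $ff'(r')^p=r'$ for $r'\in R'$. Hence both rings are perfect and $f$ is bijective. ∎

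## 8. Conclusion of the proofs

*Proof of Theorem A.* If $\Phi\ne\Phi'$, all maximal ideals are special, and Proposition 12 applies.

Let $\Phi=\Phi'$. At a special maximal ideal, $J^2$ localizes to the unit ideal. At an ordinary one it localizes to zero, by Proposition 10. So $J^2$ is a finitely generated idempotent ideal, and is generated by an idempotent. We obtain a unique decomposition $R'=R_1'\times R_2'$ in which the maximal ideals of $R_1'$ are ordinary and those of $R_2'$ are special. The same argument for $\theta^{-1}$ gives $R=R_1\times R_2$.

Let $\{i,j\}=\{1,2\}$, and let $\mathfrak p'$ be a maximal ideal belonging to the factor $R_i'$. The group $\theta(H\cap G(R_j))$ lies in $G(\mathfrak p')$ and centralizes $\theta(E(R_i))$. The reduction of the latter group contains a $Y$-translate of $\iota(\Gamma)$. By Lemma 2(a), $\theta(H\cap G(R_j))$ is trivial in the localization at $\mathfrak p'$.

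Hence $\theta(H\cap G(R_j))\subset H'\cap G(R_j')$, and equality holds by symmetry. So $\theta$ induces isomorphisms between the projections of $H$ and $H'$ to the corresponding factors. Propositions 11 and 12 apply to these isomorphisms. ∎

*Proof of Corollary C.* Sufficiency follows from the four constructions in §1. Necessity follows from Theorem A, since $(R_1')_t\times R_2'=R'_{(t,0)}$. ∎

*Proof of Corollary D.* By Lemma 3, $Z(H)$ is the kernel of the map from $H$ to the adjoint group, and likewise for $H'$. So Theorem A applies modulo the centres. Two isomorphisms that agree modulo the centres differ by a central automorphism.

For the last assertion we may assume $\Phi\in\{A_3,B_2,B_3,D_4\}$ and work over $R_1'$. Since $Y$ acts on $G_{sc}$, we may also assume $y_1=1$. Take orthogonal long roots $\alpha,\gamma$. By (8), the elements $(1+tc^0_\alpha)x_\alpha$ and $(1+tc^0_\gamma)x_\gamma$ have commuting lifts to $G_{sc}(R_1')$.

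Let $T_{sc}$ be the maximal torus of $G_{sc}$, and put $\widehat G=(G_{sc}\times T_{sc})/Z(G_{sc})$. The map $\widehat G\to G$ is smooth with central kernel. So all lifts of these two elements to $\widehat G$ commute, and $c^0_\alpha,c^0_\gamma$ lift to vectors $\hat c_\alpha,\hat c_\gamma\in\operatorname{Lie}\widehat G_{\mathbb F_2}$. Therefore
$$t\big((x_\gamma-1)\hat c_\alpha-(x_\alpha-1)\hat c_\gamma\big)=0.$$
By Proposition 5, the toral component of this equation is $t(\alpha^\vee+\gamma^\vee)=0$.

The coroot lattice is a direct summand of the cocharacter lattice of $\widehat G$. The vector $(\alpha^\vee+\gamma^\vee)/2$ is nonzero and shorter than every coroot, so it is not in the coroot lattice. Hence $\alpha^\vee+\gamma^\vee$ is nonzero modulo 2, and $t=0$. ∎
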